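\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\parr}{/\!\!/}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Id}{id}

\begin{document}

\title{A stochastic approach to strong uniqueness of the Ricci flow\\
on manifolds with non-negative complex sectional curvature}
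\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We first use stochastic representation formulae to construct distance
non-increasing solutions to the harmonic map heat flow on an arbitrary
complete super Ricci flow. We then use these maps to show that a complete
Ricci flow is determined by its initial metric whenever that metric has
non-negative complex sectional curvature. The initial metric may have
unbounded curvature and may collapse at infinity, and nothing is assumed
about the curvature at later times. This answers a question of Topping.
As a corollary, every complete Ricci flow preserves non-negative complex
sectional curvature.
\end{abstract}

\section{Introduction}

A Ricci flow $\partial_tg=-2\Ric_g$ is called \emph{complete} if each
metric $g(t)$ is complete. A complete metric of bounded curvature is the
initial value of a flow of bounded curvature \cite{Shi}, and of only one
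\cite{CZ,Kot}. Following Chen \cite{Chen}, one speaks of \emph{strong
uniqueness} if the solution is unique among all complete flows. This holds
on surfaces \cite{Top15}, and for three-manifolds of bounded non-negative
sectional curvature \cite{Chen}. Lee \cite{Lee} proved uniqueness among
flows with $|\Rm|\le C/t$, and deduced short-time strong uniqueness for
uniformly non-collapsed three-manifolds with $\Ric\geq0$. Recently Huang
and Peng \cite{HP1,HP2} extended Perelman's pseudolocality theorem to all
complete flows. They obtained strong uniqueness in every dimension when
the hypotheses of pseudolocality hold uniformly, in particular for
Euclidean space. Flower, Lee and Schulze \cite{FLS} proved uniqueness, also
from singular initial data, for flows with non-negative sectional curvature
and scaling invariant curvature estimates.

Cabezas-Rivas and Wilking \cite{CRW} constructed a Ricci flow from every
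complete metric of non-negative complex sectional curvature. This class
contains all metrics with non-negative curvature operator, and in dimension
three all metrics with non-negative sectional curvature. Their solutions
need not satisfy $|\Rm|\le C/t$: some have unbounded curvature at every
time. In his ICM lecture, Topping \cite[Section~4]{TopICM} asked whether
these solutions are unique. We prove that they are, in the strong sense and
in all dimensions (Theorem~\ref{main}).

Our starting point is the work of Guo, Philipowski and Thalmaier
\cite{GPT} on Liouville theorems for the harmonic map heat flow. They
represent the differential of a solution by a local martingale built from
damped parallel transports, and they localize by an integration by parts.
Under a super Ricci flow this requires no global curvature bound on the
domain. We use their method to construct a distance non-increasing map from
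an unknown complete flow to the flow of \cite{CRW}. That the harmonic map
heat flow preserves this property for non-negatively curved targets goes
back, on closed manifolds, to Bamler and Brendle \cite{BB}. We then show
that the map loses no volume. The idea of comparing the volumes of two
ordered flows comes from the case of surfaces \cite{Top15}. In higher
dimensions it has to be coupled with the evolution of the scalar curvature,
which is the main new step (Theorem~\ref{step}).

\section{Stochastic representation formulae}

Manifolds are connected, and flows are smooth up to $t=0$. Let $g(t)$,
$t\in[0,T]$, be a complete super Ricci flow on $M$, that is,
\[
\mathcal P:=\bigl(\tfrac12\partial_tg+\Ric_g\bigr)^\#\ge0 ,
\]
and write $\Box=\partial_t-\Delta_{g(t)}$. Let $h(t)$ be a Ricci flow on an
$n$-manifold $N$. We consider solutions $u\colon M\times[0,T]\to N$ of the
harmonic map heat flow
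\begin{equation}\label{hmf}
\partial_tu=\tau ,
\end{equation}
where $\tau$ is the tension field of $u$ with respect to $g(t)$ and $h(t)$.
In an orthonormal frame $(e_i)$ we write $u_i=du(e_i)$ and
$S_{ij}=\nabla du(e_i,e_j)$. Repeated indices are summed, so that
$\tau=S_{ii}$. We put $A=du\,du^*$. The operator norm is denoted by
$\|\cdot\|$ and the Hilbert--Schmidt norm by $|\cdot|$.

The Weitzenb\"ock formula reads
\begin{equation}\label{weitz}
\nabla_iS_{ij}=\nabla_j\tau+du(\Ric_ge_j)-\Rm_h(u_j,u_i)u_i .
\end{equation}
Let $D_t$ be $\partial_t+\frac12(\partial_tg)^\#$ on $TM$ and
$\nabla_{\partial_t}-\Ric_h$ on $u^*TN$. These derivatives are compatible
with the evolving metrics. Since $\nabla_{\partial_t}du=\nabla\tau$,
formula \eqref{weitz} gives
\begin{equation}\label{comm}
(D_t-\Delta)\,du=\B\,du-du\,\mathcal P,\qquad
\B Y:=\Rm_h(Y,u_i)u_i-\Ric_hY .
\end{equation}
If $(f_a)$ is an orthonormal eigenbasis of $A$ with eigenvalues $\mu_a$,
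then
\begin{equation}\label{Bform}
\langle\B Y,Y\rangle=\sum_a(\mu_a-1)\,\langle\Rm_h(Y,f_a)f_a,Y\rangle .
\end{equation}

\begin{notation}
The $g(t)$-distance from a fixed point is proper and locally Lipschitz on
$M\times[0,T]$. Away from that point its image under $\Box$ is bounded
below, see \cite[Lemma~8.3(a)]{Per} and \cite[Proposition~2]{KP}. By
flattening it near the point and adding a multiple of $t$, we get a proper
function $\xi\ge0$ with $|\nabla\xi|\le1$ and $\Box\xi\ge0$. The compactly
supported functions $\eta_j=(1-\xi/j)_+$ satisfy
\begin{equation}\label{cut}
\eta_j\uparrow1,\qquad|\nabla\eta_j|\le1/j,\qquad
\Box\eta_j^2\le-2|\nabla\eta_j|^2 .
\end{equation}
Inequalities involving distance functions are meant in the barrier sense.
By the local semiconcavity of distance functions, they also hold in the
sense of distributions.

Fix $(x,t)$, and let $(X_s)_{0\le s\le t}$ be the diffusion started at $x$
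with generator $\Delta_{g(t-s)}$. By \cite[Theorems~1 and~2]{KP} it does not
explode, and $\eta_j(X_s,t-s)$ is a submartingale. We put
$P_{s,t}f(x)=\E[f(X_{t-s})]$. Let $\parr_s$ be the parallel transport along
$(X_s,t-s)$ for the connection $(\nabla,D_t)$, and let $\sqrt2\,B$ be the
anti-development of $X$. The damped parallel transports $\Theta_s$ in $TM$
and $\tilde\Theta_s$ in $u^*TN$ start at the identity and solve
\[
d(\parr_s^{-1}\Theta_s)=-\parr_s^{-1}\mathcal P\,\Theta_s\,ds,\qquad
d(\parr_s^{-1}\tilde\Theta_s)=-\parr_s^{-1}\B\,\tilde\Theta_s\,ds .
\]
Note that $\|\Theta_s\|\le1$.
\end{notation}

\begin{theorem}[cf.\ {\cite[Theorem~2.3]{GPT}} for a fixed target metric]
\label{mart}
The process $\tilde\Theta_s^{-1}\,du(X_s,t-s)\,\Theta_s$ is a local
martingale.
\end{theorem}

\begin{proof}
By It\^o's formula, the parallel transport of $du(X_s,t-s)$ has drift
$-(D_t-\Delta)du$. By \eqref{comm}, the two damping terms cancel it.
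\end{proof}

\begin{corollary}[cf.\ \cite{BB} for closed manifolds]\label{lip}
Suppose that $h(t)$ has non-negative sectional curvature, that
$\Ric_h\le K$ on the image of $u$, and that $du$ is bounded. Then
$\mathsf m(t):=\sup_M\|du(\cdot,t)\|$ satisfies
\[
\mathsf m(t)\le\mathsf m(0)\exp\Bigl(K\int_0^t(\mathsf m(s)^2-1)_+\,ds\Bigr).
\]
\end{corollary}

\begin{proof}
By \eqref{Bform} we have $\B\le K(\mathsf m^2-1)_+$, so
$\|\tilde\Theta_s^{-1}\|$ is at most the exponential above. The local
martingale is therefore bounded, and
$du(x,t)=\E[\tilde\Theta_t^{-1}du(X_t,0)\Theta_t]$.
\end{proof}

The corollary assumes a bound on $du$. To obtain solutions with such a
bound, we need the linear estimates below. They are known, and we include
the proof to show that no curvature bound enters.

\begin{theorem}[cf.\ {\cite[Section~3.1]{GPT}} and \cite{TW,Cheng}]
\label{linear}
If $f$ is bounded and continuous, then
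$|\nabla P_{s,t}f|\le\|f\|_\infty/\sqrt{2(t-s)}$. If in addition $f$ is
smooth with bounded $g(s)$-gradient, then
\[
|\nabla P_{s,t}f|\le\|\nabla f\|_\infty,\qquad
P_{s,t}(f^2)-(P_{s,t}f)^2\le2(t-s)\|\nabla f\|_\infty^2 .
\]
\end{theorem}

\begin{proof}
We may take $s=0$. We may also assume that $v(\cdot,t)=P_{0,t}f$ is smooth
up to time $0$, since otherwise we can start at a small positive time.
Write $\eta(s)=\eta_j(X_s,t-s)$, with $j$ so large that $\eta(0)>0$. Let
$\zeta$ be the first zero of $\eta$, or $t$ if there is none, and set
\[
\ell_s=\exp\Bigl(-4j^{-2}\int_0^s\eta^{-2}\Bigr).
\]
The drift of $\eta^{-2}$ is at most $6j^{-2}\eta^{-4}$. Hence
$\ell^2\eta^{-2}+2j^{-2}\int_0^{\cdot}\ell^2\eta^{-4}$ is a non-negative
local supermartingale on $[0,\zeta)$. It follows that $\ell_\zeta=0$
whenever $\eta(\zeta)=0$, and that
$\E\int_0^\zeta\dot\ell^2\le8j^{-2}\eta(0)^{-2}$.

Let $e\in T_xM$ be a unit vector, and let $L_s$ be either $\ell_s$ or
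$(1-s/t)\ell_s$. The martingale $v(X_s,t-s)$ has differential
$\sqrt2\,dv(\parr_s\,dB_s)$. By Theorem~\ref{mart} with $N=\R$, the process
\[
L_s\,dv(\Theta_se)-\frac1{\sqrt2}\,v(X_s,t-s)\int_0^s\dot L\,
\langle\parr^{-1}\Theta e,dB\rangle
\]
is a local martingale. Up to time $\zeta$ the diffusion stays in a compact
set, so this process is bounded in $L^2$. Taking expectations, we get
\[
|dv(e)|\le\E\bigl[L_\zeta\,|dv|(X_\zeta,t-\zeta)\bigr]
+\frac{\|f\|_\infty}{\sqrt2}\Bigl(\E\int_0^\zeta\dot L^2\Bigr)^{1/2}.
\]
As $j\to\infty$, the two choices of $L$ give the two gradient bounds. The
variance of $f(X_t)$ equals $2\E\int_0^t|\nabla v|^2\,ds$, which gives the
last claim.
\end{proof}

\section{A priori estimates}

In this section $N$ is non-compact, and $h(t)$ is a complete Ricci flow with
distance $d_t$ and scalar curvature $R_h$. We assume that, for some $o\in N$
and $a\ge1$,
\begin{equation}\label{H}
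\sec_{h(t)}\ge0,\qquad t\,R_h(p,t)\le a\,(1+d_t(o,p))^2 .
\end{equation}
We also assume that $aT\le\eps_0$, where $\eps_0=\eps_0(n)<1$ will be
decreased finitely many times. Unless stated otherwise, $C$ and the
constants implied by $O(\cdot)$ depend only on $n$.

\subsection{Estimation of the image}

We recall \cite[Lemma~8.3(b)]{Per}. If $\Ric\le\lambda^{-2}$ on the balls of
radius $\lambda$ about the endpoints of a minimizing geodesic $\gamma$, then
$\int_\gamma\Ric(\dot\gamma,\dot\gamma)\le C/\lambda$. With \eqref{H} this
gives
\begin{equation}\label{distort}
0\ge\partial_td_t(p,q)\ge-C\sqrt{a/t}\,\bigl(1+d_t(o,p)+d_t(o,q)\bigr).
\end{equation}
For small $\eps_0$ we obtain
\begin{equation}\label{compare}
1+d_t(o,p)\le1+d_0(o,p)\le2\,(1+d_t(o,p)).
\end{equation}
We write $\Omega_r=\{p:1+d_0(o,p)\le r\}$.

\begin{lemma}\label{barrier}
Let $u$ solve \eqref{hmf} with $\|du\|\le2$. For $p\in N$ put
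$r_p=1+d_0(o,p)$ and $\Psi_p=(1+r_p^{-2}d_t(p,u)^2)^{-n}$. Then
\[
|\nabla\Psi_p|\le C\Psi_p,\qquad\Box\Psi_p\le C\sqrt{a/t}\;\Psi_p .
\]
\end{lemma}

\begin{proof}
The first bound is clear. Since $\sec_h\ge0$, the Hessian of
$d_t(p,\cdot)^2$ is at most $2h$. The chain rule and \eqref{distort} give
\[
\Box\,d_t(p,u)^2\ge-8n-C\sqrt{a/t}\,\bigl(r_p^2+d_t(p,u)^2\bigr).
\]
The second bound follows because $s\mapsto(1+s)^{-n}$ is convex and
decreasing, and $a/t\ge1$.
\end{proof}

\begin{corollary}\label{confine}
Let $u$ be as above, and let $X$ start at $(x,t)$. If
$\PP\{u(X_t,0)\in\Omega_r\}\ge1/2$, then $u(x,t)\in\Omega_{2r}$.
\end{corollary}

\begin{proof}
Take $p=u(x,t)$. The function $e^{-C\sqrt{at}}\Psi_p$ is a bounded
subsolution of the heat equation. The maximum principle, with the barrier
$\xi$, gives
\[
1=\Psi_p(x,t)\le e^{C\sqrt{at}}\,\E[\Psi_p(X_t,0)].
\]
If $r_p>2r$, then $\Psi_p(X_t,0)\le4/5$ whenever $u(X_t,0)\in\Omega_r$. The
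expectation is then at most $9/10$, which is impossible for small $\eps_0$.
\end{proof}

\begin{lemma}\label{short}
For each $r$ there are $\delta,\bar r>0$, depending on $r$ and $h$, with the
following property. Every smooth map $v\colon M\to\Omega_r$ with
$\|dv\|\le2$ at a time $t_0$ extends to a smooth solution of \eqref{hmf} on
$[t_0,\min(t_0+\delta,T)]$. This solution takes values in $\Omega_{\bar r}$
and satisfies $\|du\|\le\bar r$.
\end{lemma}

\begin{proof}
Constants in this proof depend on $r$ and $h$. Let $\iota\colon N\to\R^L$ be
a proper embedding. The nearest point projection $\pi$ is smooth on the
$2\eps$-neighbourhood of $\Omega_r$, for some $\eps>0$. Put
$Q_t(y)=(\nabla^{h(t)}d\iota)(d\pi_y\,\cdot,d\pi_y\,\cdot)$. A map into $N$
solves \eqref{hmf} if and only if, as a map into $\R^L$, it solves
\begin{equation}\label{ext}
\Box U=-Q_t(U)(dUe_i,dUe_i).
\end{equation}

Let $U^0=P_{t_0,t}v$. Theorem~\ref{linear} gives $|dU^0|\le C$. Its variance
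bound gives $\dist(U^0,\Omega_r)\le C\sqrt\delta\le\eps/2$ for small
$\delta$. If $F$ is bounded and continuous, then
$\int_{t_0}^tP_{s,t}F_s\,ds$ and its gradient are bounded by
$C\sqrt\delta\,\|F\|_\infty$. Both are continuous by local parabolic
regularity. So for small $\delta$ the map
\[
U\mapsto U^0-\int_{t_0}^tP_{s,t}\bigl[Q_s(U)(dUe_i,dUe_i)\bigr]\,ds
\]
is a contraction, in the norm $\sup|U|+\sup|dU|$, on the set of maps with
$U$ and $dU$ continuous, $|U-U^0|\le\eps/2$ and $|dU-dU^0|\le1$. Its fixed
point solves \eqref{ext}, and is smooth by local regularity.

It remains to show that $Z=U-\pi(U)$ vanishes. We have
\[
\Box Z=-(\Id-d\pi_U)\,Q_t(U)(dUe_i,dUe_i)+D^2\pi_U(dUe_i,dUe_i).
\]
The right-hand side vanishes when $U$ is replaced by $\pi(U)$, as one sees
by differentiating $\pi\circ\iota=\iota$ twice. Hence
$|\Box Z|\le C(|Z|+|dZ|)$. As $Z$ is bounded and vanishes at time $t_0$,
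Duhamel's formula gives
$\sup(|Z|+|dZ|)\le C\sqrt\delta\,\sup(|Z|+|dZ|)$. So $Z=0$.
\end{proof}

\begin{theorem}\label{exist}
Let $g(t)$ be a complete super Ricci flow on $M\times[0,T]$, and let
$u_0\colon M\to N$ be smooth with $\|du_0\|\le1$ at time $0$. Then
\eqref{hmf} has a smooth solution on $M\times[0,T]$ with initial value $u_0$
and $\|du\|\le1$.
\end{theorem}

\begin{proof}
Fix $r\ge1$. By \cite{Sha} there is a $1$-Lipschitz retraction of $(N,h(0))$
onto a compact convex set containing $\Omega_{r+1}$. We smooth it in the
usual way, by embedding $N$ isometrically, mollifying and projecting back.
This gives $r'$ and, for each $\eps>0$, a smooth map
$\sigma\colon N\to\Omega_{r'}$ with $\|d\sigma\|\le1+\eps$ which is the
identity on $\Omega_r$. We start the flow at $\sigma\circ u_0$.

Suppose that the solution has been constructed on $[0,t_0]$, with
$\|du\|\le2$ and with values in $\Omega_{2r'}$. Lemma~\ref{short} extends it
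by a time $\delta$, and neither $\delta$ nor the bounds in that lemma depend
on $\eps$ or $t_0$. On the extended interval, Corollary~\ref{lip} gives
\[
\log^+\mathsf m(t)\le\eps+C(r',h)\int_0^t\log^+\mathsf m(s)\,ds .
\]
If $\eps$ was chosen small enough, then $\mathsf m\le1+1/r$. By
Corollary~\ref{confine}, the values remain in $\Omega_{2r'}$. By induction
we obtain a solution $u^r$ on $[0,T]$ with $\|du^r\|\le1+1/r$.

Let $K\subset M$ be compact, and choose $j$ with $\eta_j\ge1/2$ on
$K\times[0,T]$. Since $\eta_j$ is a submartingale along $X$, a diffusion
started in $K\times[0,T]$ ends in the support of $\eta_j(\cdot,0)$ with
probability at least $1/2$. For large $r$ we have $u^r(\cdot,0)=u_0$ on that
support. By Corollary~\ref{confine}, the sets $u^r(K\times[0,T])$ lie in a
fixed compact set. Local $L^p$ and Schauder estimates for \eqref{ext} now
give a subsequence which converges smoothly on compact subsets of
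$M\times[0,T]$.
\end{proof}

\subsection{Estimation of the volume}

For the rest of this section, $M=N$ is oriented and $g(t)$ is a complete
Ricci flow with $g(0)=h(0)$. Then $R_g\ge0$ by \cite[Corollary~2.3]{Chen}.
We let $u$ be the solution given by Theorem~\ref{exist} for $u_0=\Id$. An
integral without indication of the domain is taken over $M$ with respect to
$\vol_{g(t)}$, and tensors on $N$ are evaluated along $u$. The Jacobian $J$
is defined by $u^*\vol_h=J\vol_g$, so that $|J|\le1$.

\begin{lemma}\label{volume}
For all $t\in[0,T]$ and $r\ge1$,
\begin{equation}\label{volbound}
\vol_{g(t)}\{u(\cdot,t)\in\Omega_r\}\le Cr^{2n}.
\end{equation}
Moreover, there is $t_*\in(0,T]$ such that
\begin{equation}\label{degree}
\int f(u)\,J=\int_Nf\,d\vol_{h(t)}\qquad
\text{for all $t\le t_*$ and $f\in C_c(N)$.}
\end{equation}
\end{lemma}

\begin{proof}
Write $\Psi=\Psi_o$ and $\eta=\eta_j$. We test the inequality for $\eta^2$
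in \eqref{cut} against $\Psi$, and the inequality for $\Psi$ in
Lemma~\ref{barrier} against $\eta^2$. Since $R_g\ge0$,
\[
\frac d{dt}\int\eta^2\Psi\le\int\Bigl(C\sqrt{a/t}\,\eta^2\Psi
+4\eta|\nabla\eta||\nabla\Psi|-2|\nabla\eta|^2\Psi\Bigr)
\le C\sqrt{a/t}\int\eta^2\Psi .
\]
Hence $\int\Psi\le e^{C\sqrt{at}}\,m_0$, where $m_0$ is the value of
$\int\Psi$ at time $0$. Bishop's inequality gives $m_0\le C$, and
\eqref{volbound} follows.

By \eqref{volbound} and the area formula, $u(\cdot,t)$ pushes $J\vol_g$
forward to $\deg_t\cdot\vol_h$, where $\deg_t$ is a locally integrable
integer-valued function. For a compactly supported $(n-1)$-form $\omega$ on
$N$, \eqref{volbound} also gives
\[
\int_N\deg_t\,d\omega=-\lim_{j\to\infty}\int_Md\eta_j\wedge u^*\omega=0 .
\]
So $\deg_t$ is a constant integer.

As $t\to0$, both $\Psi\vol_g$ and $\Psi J\vol_g$ converge locally uniformly
to the same measure of mass $m_0$. Since $\limsup\int\Psi\le m_0$, no mass
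escapes, and $\int\Psi J\to m_0$. On the other hand,
\[
\int\Psi J=\deg_t\int_N(1+d_t(o,\cdot)^2)^{-n}\,d\vol_{h(t)} .
\]
The last integral tends to $m_0$ by \eqref{compare} and dominated
convergence. Thus $\deg_t=1$ for small $t$.
\end{proof}

\subsection{Estimation of the defect}\label{defect}

The estimates of this subsection are local in the target. They use only
$\|du\|\le1$, $\sec_h\ge0$, $R_g\ge0$, the identity \eqref{degree} and the
cut-off functions. We may therefore apply them after a parabolic rescaling
of both flows.

Let $I=[t_0,t_1]$ be an interval of length at most $1$ on which
\eqref{degree} holds. Let $\Lambda\ge1$ and $d=d_{t_1}(o,\cdot)$, and assume
that
\begin{equation}\label{unit}
|\nabla^i\Rm_h|\le C\quad(0\le i\le10)\qquad
\text{on }\{d\le\Lambda+5\}\times I .
\end{equation}
Let $V<\infty$ bound $\vol_{g(t)}\{d(u)\le\Lambda+5\}$ for all $t\in I$. We
put
\[
k=g-u^*h,\quad b=1-J,\quad\rho=R_g-R_h(u),\quad
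z=e^{-\rho}-1,\quad\psi=z+\rho ,
\]
and define the \emph{defect}
\[
\Q=b+|S|^2+\psi .
\]
Each of its three terms is non-negative and vanishes at time $0$. The
eigenvalues of $A$ lie in $[0,1]$, so $0\le1-\mu_a\le2b$. On the set
$\{d(u)\le\Lambda+5\}$, where all computations take place, we also have
$\rho\ge-C$. Hence
\begin{equation}\label{elem}
0\le\tr k\le2nb,\quad|k|+|\Id-A|+|\B|\le Cb,\quad
|z|\le C,\quad z^2+|z+\rho e^{-\rho}|\le C\psi .
\end{equation}

\begin{lemma}\label{pointwise}
Let $Y=\operatorname{adj}(du)\,\tau$, so that $du(Y)=J\tau$, and put
\[
W_i=\Ric_h(S_{ij},u_j)-\Ric_h(\tau,u_i),\qquad
L=(\nabla_{u_j}\Ric_h)(\tau,u_j)-(\nabla_{u_i}\Ric_h)(S_{ij},u_j).
\]
Then
\begin{align}
\Box|du|^2&\le-2|S|^2,\label{p1}\\
\rho J&=\dv(\nabla J-Y)+O(b+|S|^2),\label{p2}\\
\Box\rho&\ge4(\dv W+L)-C(b+|S|^2).\label{p3}
\end{align}
\end{lemma}

\begin{proof}
Here $\mathcal P=0$, and $\B\le0$ by \eqref{Bform}. So \eqref{p1} follows
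from \eqref{comm}.

By Cartan's formula,
$\partial_t(u^*\vol_h)=(\dv Y-R_hJ)\vol_g$. This means that
$\partial_tJ=\dv Y+\rho J$. On the other hand, $J=\det du$, and
\eqref{comm} and \eqref{elem} give $\Box J=O(b+|S|^2)$. This proves
\eqref{p2}.

Pair \eqref{weitz} with $\Ric_hu_j$, and move the derivatives off $S$ and
$\tau$. We get
\[
\langle\Ric_g,u^*\Ric_h\rangle=\dv W+L+|\Ric_h|^2+O(b+|S|^2).
\]
Since $|u^*\Ric_h|^2=|\Ric_h|^2+O(b)$, it follows that
\[
|\Ric_g|^2\ge2\langle\Ric_g,u^*\Ric_h\rangle-|u^*\Ric_h|^2
\ge|\Ric_h|^2+2(\dv W+L)-C(b+|S|^2).
\]
Now \eqref{p3} follows from the identities $\Box R_g=2|\Ric_g|^2$ and
$\Box(R_h(u))=2|\Ric_h|^2+\langle\Id-A,\nabla^2R_h\rangle$.
\end{proof}

We next integrate these formulae. Let $\varphi\ge0$ be a smooth
time-independent function supported in $\{d\le\Lambda+4\}$, and put
\[
\Phi=\varphi(u),\qquad f=\Delta_h\varphi-R_h\varphi,\qquad
\mathcal R=2\,d\varphi(\tau)+\langle A-\Id,\nabla^2\varphi\rangle .
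\]
For a smooth function $F\ge0$ we have
\[
(\partial_t+\Delta-R_g)(F\Phi)=\Phi(\Box F-\rho F)+F(f+\mathcal R)
+2\dv(\Phi\nabla F).
\]
With $\eta=\eta_j$ we have $\partial_t\eta^2\le\Delta\eta^2$, and therefore
\begin{equation}\label{balance}
\frac d{dt}\int\eta^2F\Phi\le\int\eta^2\bigl(\Phi(\Box F-\rho F)
+F(f+\mathcal R)\bigr)-4\int\eta\,\Phi\,\langle\nabla\eta,\nabla F\rangle .
\end{equation}

The weights $\varphi$ will be functions of a smoothed distance $\tilde d$.
We define $\tilde d(p)$ as the average of $d\circ\exp_p$ against a fixed
radial mollifier of small radius in $T_pN$, using the metric $h(t_1)$. On
$\{d\le\Lambda+4\}$ we then have $|\tilde d-d|\le1/2$, and the derivatives
of $\tilde d$ of orders $1$ to $4$ are bounded by $C$. This is seen by
lifting to a tangent space, so no injectivity radius is needed. By
\eqref{unit}, the same bounds hold for every metric $h(t)$ with $t\in I$.

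\begin{lemma}\label{crude}
We have $\displaystyle\int_I\int_{\{d(u)\le\Lambda+1\}}\Q\,dt\le CV$.
\end{lemma}

\begin{proof}
Take $\varphi=\chi^2$, where $\chi$ is a cut-off function of $\tilde d$
which equals $1$ on $\{d\le\Lambda+1\}$. Take $F=1+|du|^2$. Then
\[
-\rho F\le C-\rho_+,\qquad|F(f+\mathcal R)|\le C(1+\chi|S|),\qquad
|\nabla F|\le C|S|.
\]
By \eqref{p1} and Young's inequality, the right-hand side of
\eqref{balance} is at most $CV-\int\eta^2\Phi(|S|^2+\rho_+)$ for large $j$.
Integrate in time, let $j\to\infty$, and use $\psi\le\rho_++C$.
\end{proof}

From now on, $\varphi=\beta(\Lambda-\tilde d)$, where $\beta\ge0$ is a fixed
smooth function with $\beta(s)=0$ for $s\le0$ and $\beta(s)=e^s$ for
$s\ge1$. Put
\[
w=e^{\Lambda-d}\,\mathbf 1_{\{d\le\Lambda+1\}},\qquad q(t)=\int\Q\,w .
\]
Then
\begin{equation}\label{weights}
|\nabla^i\varphi|\le Cw\quad(0\le i\le4),\qquad
w\le C\varphi+C\,\mathbf 1_{\{d\le\Lambda+1\}} .
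\end{equation}
By Lemma~\ref{crude}, $q$ is integrable on $I$.

The defect is quadratic in $S$ and in $z$ near zero, but \eqref{balance}
contains terms which are linear in these quantities. The next lemma shows
that their integrals are controlled by the defect all the same.

\begin{lemma}\label{linterms}
Let $t\in I$ be a time with $q(t)<\infty$.
\begin{itemize}
\item[(i)] Let $H$ be a covariant $3$-tensor on $N$ with
$|H|+|\nabla H|\le Cw$, and let $\phi$ be a function with
$|\nabla\phi|+|\nabla^2\phi|\le Cw$. Then each of $H(S_{ij},u_i,u_j)$,
$H(\tau,u_j,u_j)$ and $d\phi(\tau)$ has an integral of absolute value at
most $C\int b(1+|S|)w$.
\item[(ii)] If $|\phi|+|\nabla\phi|+|\nabla^2\phi|\le Cw$, then
$\bigl|\int z\,\phi(u)\bigr|\le Cq(t)$.
\end{itemize}
\end{lemma}

\begin{proof}
All vector fields below are integrable, so the cut-off functions $\eta_j$
justify the integrations by parts.

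(i) We have
\[
S_{ij}=\langle S_{ij},u_l\rangle u_l+(\Id-A)S_{ij},\qquad
2\langle S_{ij},u_l\rangle=\nabla_lk_{ij}-\nabla_ik_{jl}-\nabla_jk_{il}.
\]
So, up to $O(b|S|w)$, the first two expressions are sums of complete
contractions of $u^*H\otimes\nabla k$. We integrate by parts and use
$|k|\le Cb$ and $|\nabla(u^*H)|\le C(1+|S|)w$. The third expression is
$\frac1n(d\phi\otimes h)(\tau,u_j,u_j)+O(b|S|w)$.

(ii) Since $z=-\rho J+\psi J+zb$, it suffices to bound $\int\rho J\phi(u)$.
By \eqref{p2} and $du(Y)=J\tau$, this integral equals
\[
-\int b\,\Delta(\phi(u))+\int(1-b)\,d\phi(\tau)+O(q).
\]
Now use (i) and $|\Delta(\phi(u))|\le C(1+|S|)w$.
\end{proof}

\begin{theorem}\label{step}
There is $\delta=\delta(n)\in(0,1)$ such that, if $t_1-t_0\le\delta$, then
\[
\int_{t_0}^{t_1}q(t)\,dt\le C\bigl(q(t_0)+V\bigr).
\]
\end{theorem}

\begin{proof}
We may assume that $q(t_0)<\infty$. Put
\[
y(t)=\int z\,\Phi,\qquad m(t)=\int_N\varphi\,d\vol_{h(t)} .
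\]
By \eqref{degree}, $m=\int J\Phi$ and $m'=\int Jf$. We apply \eqref{balance}
to two functions $F$. In both cases Lemma~\ref{crude} allows us to integrate
in time and let $j\to\infty$.

\smallskip
\emph{The scalar curvature.} Take $F=e^{-\rho}=1+z$. By \eqref{p3},
\[
\Box F\le-4F(\dv W+L)-F|\nabla\rho|^2+C(b+|S|^2).
\]
We integrate the divergence by parts in \eqref{balance}. This produces the
term $-4\eta^2\Phi F\langle\nabla\rho,W\rangle$, and the last term of
\eqref{balance} is $4\eta\Phi F\langle\nabla\eta,\nabla\rho\rangle$. Both
are absorbed by $-\eta^2\Phi F|\nabla\rho|^2$, at the cost of
$C\Phi(|S|^2+|\nabla\eta|^2)$. The terms which still contain $\nabla\eta$
vanish in the limit, and we get
\[
\Bigl[\int F\Phi\Bigr]_{t_0}^t\le\int_{t_0}^t\Bigl(Cq+\int
\bigl(Ff+F\mathcal N-\rho F\Phi\bigr)\Bigr)ds,
\]
where $\mathcal N=\mathcal R+4\langle\nabla\Phi,W\rangle-4\Phi L$. We
estimate the three terms in turn.
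\begin{itemize}
\item Since $F=J+b+z$, Lemma~\ref{linterms}(ii) with $\phi=f$ gives
$\int Ff\le m'+Cq$.
\item Up to $O(bw)$, the function $\mathcal N$ is a sum of terms covered by
Lemma~\ref{linterms}(i). Also $|z\mathcal N|\le C\Q w$ by \eqref{elem}. So
$\int F\mathcal N\le Cq$.
\item By \eqref{elem}, $-\rho F=z+O(\psi)$. So $-\int\rho F\Phi\le Cq$ by
Lemma~\ref{linterms}(ii) with $\phi=\varphi$.
\end{itemize}
Now $\int F\Phi-m=y+\int b\Phi$ and $b\ge0$. Moreover $|y(t_0)|\le Cq(t_0)$
by Lemma~\ref{linterms}(ii). Therefore
\begin{equation}\label{ybound}
y(t)\le Cq(t_0)+C\int_Iq\,ds\qquad(t\in I).
\end{equation}

\emph{The volume.} Take $F=n+1+|du|^2=c-\tr k$, where $c=2n+1$. Then
\[
\int F\Phi-c\,m=\int(cb-\tr k)\Phi,\qquad b\le cb-\tr k\le cb .
\]
We have $\Box F\le-2|S|^2$ and $-\rho F=(z-\psi)F\le cz-\psi+Cb$. By
Lemma~\ref{linterms}(i),
\[
\int F(f+\mathcal R)\le c\,m'+C\int b(1+|S|)w .
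\]
Hence, for $t\in I$,
\begin{equation}\label{bbound}
\int b\,\Phi\,\Big|_t+\int_{t_0}^t\!\int(|S|^2+\psi)\Phi\,ds
\le Cq(t_0)+c\int_{t_0}^ty\,ds+C\int_I\int b(1+|S|)w\,ds .
\end{equation}

\emph{Conclusion.} Consider the finite quantity
\[
\mathcal E=\sup_{t\in I}\int b\,\Phi+\int_I\int(|S|^2+\psi)\Phi\,ds .
\]
By \eqref{weights}, Lemma~\ref{crude} and $b\le2$,
\[
\int_Iq\,ds\le C(\mathcal E+V),\qquad
\int_I\int b\,w\,ds\le C\delta\,(\mathcal E+V).
\]
By the Cauchy--Schwarz inequality, the last term of \eqref{bbound} is
therefore at most $C\sqrt\delta\,(\mathcal E+V)$. Inserting \eqref{ybound}
into \eqref{bbound}, we obtain
\[
\mathcal E\le Cq(t_0)+C\sqrt\delta\,(\mathcal E+V).
\]
For small $\delta$ this gives $\mathcal E\le C(q(t_0)+V)$, and the claim
follows.
\end{proof}

\section{Uniqueness theorems}

We now prove strong uniqueness in two settings. In the first, one of the two
flows is known to satisfy \eqref{H}. In the second, only the initial metric
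is restricted.

\subsection{Non-negatively curved flows of quadratic curvature growth}

\begin{theorem}\label{weakstrong}
Let $h(t)$, $t\in[0,T]$, be a complete Ricci flow with non-negative
sectional curvature on a non-compact manifold $M$. Suppose that
\[
t\,R_h(p,t)\le a\,(1+d_t(o,p))^2
\]
for some $o\in M$ and $a\ge1$. Then every complete Ricci flow $g(t)$ on
$M\times[0,T]$ with $g(0)=h(0)$ is equal to $h(t)$.
\end{theorem}

\begin{proof}
The hypotheses persist if we pass to a covering or move the initial time
forward. So we may assume that $M$ is oriented, and it suffices to prove
$g=h$ for a short time. In particular we may assume that $aT\le\eps_0$. Let
$u$ and $t_*$ be as in Lemma~\ref{volume}. Fix $t\in(0,t_*]$ and a large
number $r$, and put $\alpha=ar^2$.

\smallskip
\emph{Time steps.} On $\Omega_{50r}$ we have $|\Rm_h|\le C\alpha/s$ at time
$s$. By \eqref{compare} and Shi's local estimates \cite{Shi},
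$|\nabla^l\Rm_h|\le C(\alpha/s)^{1+l/2}$ on $\Omega_{20r}$ for $l\le10$.
Since $h$ is smooth up to time $0$ on this compact set, every sufficiently
small $\eps>0$ satisfies
\begin{equation}\label{shift}
|\nabla^l\Rm_h|\le C\Bigl(\frac\alpha{s+\eps}\Bigr)^{1+l/2}
\qquad\text{on }\Omega_{20r}\times[0,T],\quad l\le10,
\end{equation}
with $C$ still depending only on $n$. Let $\theta=1+\delta/(2\alpha)$. We
choose an integer $\nu$ so large that $\eps=t/(\theta^\nu-1)$ satisfies
\eqref{shift} and $\eps\le t$. For $0\le i\le\nu$ put
\[
s_i=\eps(\theta^i-1),\qquad\lambda_i=\sqrt{(s_i+\eps)/\alpha},
\]
and let $I_i=[s_{i-1},s_i]$ for $i\ge1$. Then $s_0=0$, $s_\nu=t$,
$\lambda_i=\sqrt\theta\,\lambda_{i-1}\le1$ and
$|I_i|=\frac\delta2\lambda_{i-1}^2$. Summing a geometric series, we get
\begin{equation}\label{loss}
\sum_{i=1}^\nu\lambda_i\le C\alpha\lambda_\nu\le Cr\sqrt{aT}.
\end{equation}

\emph{Weights.} Let $\kappa=\kappa(n)$ be a large constant, to be fixed
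below. Define radii by $r_\nu=r$ and $r_{i-1}=r_i+\kappa\lambda_i$. By
\eqref{loss}, all $r_i$ are at most $2r$ if $\eps_0$ is small. Write
$d^{(i)}=d_{s_i}(o,\cdot)$. By \eqref{compare}, the balls
$\{d^{(i)}\le r_i+5\lambda_i\}$ lie in $\Omega_{5r}$. Put
\[
w_i=\exp\Bigl(\frac{r_i-d^{(i)}}{\lambda_i}\Bigr)\,
\mathbf 1_{\{d^{(i)}\le r_i+\lambda_i\}} .
\]
By \eqref{shift} and \cite[Lemma~8.3(b)]{Per}, we have
$d^{(i-1)}\le d^{(i)}+C\lambda_i$ on $\Omega_{5r}$. So on the support of
$w_i$, for large $\kappa$,
\[
r_{i-1}-d^{(i-1)}\ge r_i-d^{(i)}+(\kappa-C)\lambda_i\ge0 .
\]
Since $\lambda_{i-1}\le\lambda_i$, it follows that
\begin{equation}\label{gain}
w_i\le e^{C-\kappa}\,w_{i-1}.
\end{equation}

\emph{Iteration.} Let $\Q_i$ be the defect of the flows rescaled by
$\lambda_i^{-2}$, that is,
\[
\Q_i=b+\lambda_i^2|S|^2
+\bigl(e^{-\lambda_i^2\rho}-1+\lambda_i^2\rho\bigr),
\]
and put
\[
q_i=\frac1{|I_i|}\int_{I_i}\int\Q_i\,w_i(u)\,ds .
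\]
For $i\ge2$, the interval $I_{i-1}\cup I_i$ has rescaled length at most
$\delta$, and each of its two parts has rescaled length at least
$\delta/8$. On it, \eqref{unit} holds with $\Lambda=r_i/\lambda_i$, by
\eqref{shift}. We apply Theorem~\ref{step} with $t_1=s_i$ and average over
$t_0\in I_{i-1}$. The volumes on both sides scale by the same factor, so
\eqref{volbound} yields
\[
q_i\le\frac C{|I_{i-1}|}\int_{I_{i-1}}\int\Q_i\,w_i(u)\,ds+Cr^{2n}.
\]
On the domain of integration $\lambda_i^2\rho\ge-C$, and hence
$\Q_i\le C\Q_{i-1}$. By \eqref{gain}, we can now fix $\kappa$ so that
\[
q_i\le\tfrac12q_{i-1}+Cr^{2n}.
\]
For $i=1$ we apply Theorem~\ref{step} with $t_0=0$, where the defect
vanishes, and get $q_1\le Cr^{2n}$. Thus $q_\nu\le Cr^{2n}$.

Let $K\subset M$ be compact. For large $r$ we have $w_\nu(u)\ge e^{r/2}$ on
$K\times[0,T]$, so that
\[
\frac1{|I_\nu|}\int_{I_\nu}\int_Kb\,ds\le Cr^{2n}e^{-r/2}.
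\]
As $r\to\infty$, the interval $I_\nu$ shrinks to $\{t\}$. Hence $b=0$ on
$K\times\{t\}$. So $b=0$, and therefore $k=0$, on $M\times[0,t_*]$. The maps
$u(\cdot,t)$ are then local isometries, and $\partial_tu=\tau=0$. Thus
$u=\Id$ and $g=h$ on $[0,t_*]$.
\end{proof}

\begin{remark}
Quadratic growth is what the proof can tolerate. By \eqref{loss}, the
iteration loses a radius of order $\sqrt{\alpha t}$, and this has to be a
small fraction of $r$.
\end{remark}

\subsection{Initial metrics of non-negative complex sectional curvature}

A metric has \emph{non-negative complex sectional curvature} if the complex
linear extension of its curvature tensor satisfies
$\langle\Rm(v,w)\bar w,\bar v\rangle\ge0$ for all complexified tangent
vectors $v,w$. This implies $\sec\ge0$.

We use the following result of \cite[Theorem~1 and its proof]{CRW}. Let
$g_0$ be a complete metric of non-negative complex sectional curvature on a
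non-compact, simply connected manifold $M$. Then there are $T>0$ and a
complete Ricci flow $h(t)$, smooth on $M\times[0,2T]$, with $h(0)=g_0$ and
with non-negative complex sectional curvature. For $t>0$ this flow is a
smooth pointed limit of flows on closed manifolds with the same curvature
condition. By Brendle's theorem \cite{Bre} it therefore satisfies the trace
Harnack inequality
\begin{equation}\label{harnack}
\partial_tR_h+\frac{R_h}t+2\langle\nabla R_h,v\rangle+2\Ric_h(v,v)\ge0
\qquad\text{for all tangent vectors }v,
\end{equation}
as is also noted in \cite{CL}.

\begin{lemma}[cf.\ {\cite[Section~7.2]{Per}}]\label{growth}
This flow satisfies \eqref{H} on $[0,T]$, for some $a\ge1$.
\end{lemma}

\begin{proof}
Let $\mathcal L(p)$ be the infimum of
\[
\int_T^{2T}e(s)\,ds,\qquad e(s)=R_h(\gamma(s),s)+|\dot\gamma(s)|^2_{h(s)},
\]
over all curves with $\gamma(T)=p$ and $\gamma(2T)=o$. Since $R_h\ge0$,
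$h(s)\ge h(2T)$ and $h(2T)$ is complete, minimizing sequences stay in a
compact set. So minimizers exist and $\mathcal L$ is locally Lipschitz. A
minimizer solves
$\nabla_{\dot\gamma}\dot\gamma=\frac12\nabla R_h+2\Ric_h\dot\gamma$. By
\eqref{harnack},
\[
\dot e=\partial_sR_h+2\langle\nabla R_h,\dot\gamma\rangle
+2\Ric_h(\dot\gamma,\dot\gamma)\ge-e/s .
\]
Hence $s\,e(s)$ is non-decreasing, and $\mathcal L(p)\ge e(T)\,T\log2$.

By the first variation formula, $|\nabla\mathcal L|=2|\dot\gamma(T)|$ almost
everywhere. So $\sqrt{1+\mathcal L}$ is Lipschitz for $h(T)$, with constant
$(T\log2)^{-1/2}$. Since $R_h(p,T)\le e(T)$, we obtain
$T\,R_h(p,T)\le a(1+d_T(o,p))^2$ for some $a\ge1$. Finally, $t\,R_h(p,t)$ is
non-decreasing in $t$ by \eqref{harnack}, and $d_T\le d_t$ for $t\le T$.
\end{proof}

\begin{theorem}\label{main}
Let $(M,g_0)$ be a complete Riemannian manifold of non-negative complex
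sectional curvature. Then any two complete Ricci flows on $M\times[0,T]$
with initial metric $g_0$ coincide, and they have non-negative complex
sectional curvature at all times.
\end{theorem}

\begin{proof}
We may lift both flows to the universal cover. If it is compact, the
statement is classical \cite{Ham,BS}. Otherwise, let $t_1$ be the supremum
of the times up to which the two flows coincide and have non-negative
complex sectional curvature. By continuity, both properties hold at time
$t_1$.

Suppose that $t_1<T$, and let $h$ be the flow of \cite{CRW} starting from
the common metric at time $t_1$. By Lemma~\ref{growth} and
Theorem~\ref{weakstrong}, both flows equal $h$ for a short time after
$t_1$. This contradicts the definition of $t_1$.
\end{proof}

\begin{corollary}
Let $g(t)$ be a complete Ricci flow whose initial metric has non-negative
complex sectional curvature. Then $g(t)$ agrees with the solution of
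Cabezas-Rivas and Wilking as long as both exist, and every isometry of
$g(0)$ is an isometry of $g(t)$.
\end{corollary}

\begin{corollary}
Strong uniqueness holds for every complete manifold with non-negative
curvature operator, and for every complete three-manifold with non-negative
sectional curvature.
\end{corollary}

\begin{remark}
In dimension three, the last corollary removes the upper curvature bound
from \cite[Theorem~1.1]{Chen}. For non-negative sectional curvature, it also
removes the non-collapsing assumption from \cite{Lee}. In all dimensions,
Theorem~\ref{main} applies to the solutions of \cite[Theorem~4]{CRW}, whose
curvature is unbounded at positive times. These lie outside the classes
considered in \cite{Lee,HP1,FLS}. Unlike \cite{FLS}, we do not treat
singular initial data.
\end{remark}

\end{document}
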